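\documentclass{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[inline]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\B}{\mathcal B}
\newcommand{\Lang}{\mathcal L}
\newcommand{\Obj}{\mathfrak O}
\newcommand{\N}{\mathbb N}
\newcommand{\PA}{{\sf PA}}
\newcommand{\ZFC}{{\sf ZFC}}
\newcommand{\SUB}{{\sf SUB}}
\newcommand{\K}{{\sf K}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\mem}{\mathrel{E}}
\newlist{Cases}{enumerate}{1}
\setlist[Cases]{label={\sc Case \arabic*},wide,labelwidth=!,labelindent=0pt}

\begin{document}

\title{Subtle Goodstein Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
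We present a Goodstein process whose termination follows from large cardinals and cannot be proven in $\ZFC$, unless $\ZFC$ is inconsistent.
It uses only addition and multiplication: a number is written as a polynomial in several bases, and each base is written as a polynomial in earlier ones.
Over Peano arithmetic, termination is equivalent to the $1$-consistency of $\ZFC$ with $n$-subtle cardinals for each $n$.
The same holds for the associated Goodstein walks.
\end{abstract}

\section{Introduction}

Goodstein's theorem \cite{Goodstein} concerns a process that anyone can carry out by hand: write a number in hereditary base $2$, increase the base, subtract one, and repeat.
The process always reaches zero, and Kirby and Paris \cite{KP} showed that Peano arithmetic ($\PA$) does not prove this.
It is the best known example of incompleteness with no metamathematical content.
It is also an easy theorem of set theory.
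One would like to know whether the axioms that mathematicians actually use can fail to settle a question of this kind.

Stronger Goodstein principles have been obtained by enriching the notation for numbers.
The Ackermann function gives a principle that is not predicatively provable \cite{AFWW}.
Fern\'andez-Duque and Weiermann \cite{FWFast} reach independence from Kripke-Platek set theory by means of a fast-growing hierarchy indexed by the ordinals below $\varepsilon_0$.
They also treat {\em Goodstein walks} \cite{FWWalk}, in which the representation of each number may be chosen along the way, and they ask about principles of greater strength.
Gjetaj and Weiermann \cite{GW} have since reached ${\sf ID}_2$.
The fractal and Ouroboros principles \cite{FWFractal,FMW} attain the strength of Kripke-Platek set theory with ordinary exponentiation, by using many bases at once.
In all of these works, independence is proven by matching the process with a known ordinal analysis, and the theories involved are far weaker than second-order arithmetic.

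Our goal is to give a Goodstein principle that lies beyond $\ZFC$, and to determine its strength exactly.
The process writes numbers as polynomials in several bases.
The notation is hereditary, in that each base comes with a polynomial expressing its predecessor in terms of other bases.
A step consists of enlarging the bases and subtracting one, and it is computable in elementary time.
Unlike in the classical process, the notation for a number is carried over from the previous step and is not recomputed from its value.

The relevant large cardinals are the $n$-subtle cardinals of Baumgartner \cite{Baumgartner}.
They are inaccessible, and a measurable cardinal is $n$-subtle for every $n$.
Let $\SUB$ be $\ZFC$ together with the axioms `there is an $n$-subtle cardinal', one for each $n\geq 1$.
A theory is {\em $1$-consistent} if every $\Sigma^0_1$ sentence it proves is true.
Our main result (Theorem \ref{theoMain}) is that, provably in $\PA$,
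\begin{quote}
\em the process always terminates if and only if $\SUB$ is $1$-consistent.
\end{quote}
The proof uses no ordinal analysis.
We show directly that an inconsistency would keep the process running forever.

Finite statements that require subtle cardinals were first found by Friedman \cite{FriedmanFinite}; his are Ramsey-type theorems about families of finite functions.
We borrow from him the use of strong indiscernibles to recover large cardinals \cite{FriedmanFinite,FriedmanSubtle}, and the theory in Section \ref{secTheory} is modelled on his upper shift kernels \cite{FriedmanKernel}.
Our ordinal assignment is defined in the manner of Carlson's patterns of resemblance \cite{Carlson}.
The base change is related to the growth rule of Buchholz's hydra \cite{Buchholz}, and to the copying of configurations of critical points that Dougherty \cite{Dougherty} and Qi \cite{Qi} use to obtain lower bounds for Laver tables.
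The idea of running a classical proof as a computation that suspends and resumes its branches is taken from Coquand \cite{Coquand}.

\section{General outline}

Let us begin with an example.
Take the bases $x=2$ and $y=3$, with predecessors written as $x-1=1$ and $y-1=x$.
We start with the number $6=xy$, whose predecessor is $xy-1=y+x$.
Now consider the list $x,y,xy$.
To change the base, we add to each of $x$ and $y$ the predecessor of the next entry in the list, {\em shifted down.}
Shifting down replaces $y$ by $x$, and replaces $x$ by a new base $u$ with the old definition of $x$.
The result is
\[u-1=1,\qquad x-1=1+u,\qquad y-1=x+(x+u).\]
Thus $u=2$, $x=4$, $y=11$, and our number $xy$ has become $44$.
We subtract one by borrowing, and obtain
\[43=3\cdot y+(y-1)=3\cdot y+x+x+u.\]
The next step does the same with the last summand, $u$.
The sequence begins $6,43,54,53,52,83$.

Sections \ref{secNot} and \ref{secBC} define the notation and the base change.
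In Section \ref{secOrd} we use subtle cardinals to assign ordinals to bases and to their products, in such a way that base change does not disturb the assignment.
Termination follows in Section \ref{secWalk}, both for the process and for its walks (Theorem \ref{theoWalk}).

The remaining sections prove the converse.
Section \ref{secTheory} introduces a theory $\K$ of a truth predicate that is invariant under shifting a sequence of constants, and shows that the consistency of $\K$ implies the $1$-consistency of $\SUB$.
Section \ref{secInd} shows that a refutation of $\K$ can be executed along a Goodstein sequence, with bases interpreting the constants.
Each base change stores a copy of the current state of the computation inside the bases, and subtraction later brings the stored states back.
The execution never halts, so the sequence never reaches zero.
Section \ref{secConc} collects some open questions.

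\section{Hereditary polynomial notation}\label{secNot}

We fix an infinite supply of symbols, called {\em bases.}
A {\em product} is a finite word $z_1\cdots z_d$ of bases.
The $z_i$ are its {\em factors} and $d$ is its {\em degree;} the empty product is written $1$.
A {\em divisor} of a product is obtained by deleting some factors and permuting the rest, and it is {\em proper} if some factor was deleted.
A {\em polynomial} is a finite list of products, called its {\em summands,} which we write as a sum.
For $c\in\N$, the expression $c\cdot M$ abbreviates $c$ copies of $M$.

\begin{definition}
A {\em base system} $\B$ is a finite set of bases, with a non-empty polynomial $P_x$ in these bases for each $x\in\B$, such that:
\begin{enumerate}
\item the transitive closure of the relation `$z$ occurs in $P_x$', written $z\prec x$, is irreflexive;
\item every summand of every $P_x$ is {\em chained,} meaning that any two distinct factors of it are $\prec$-comparable.
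\end{enumerate}
The {\em value} of a base is given recursively by $|x|=|P_x|+1$, where sums and products are evaluated as usual.
\end{definition}

Every base has value at least $2$, and distinct bases may have the same value.
The {\em standard system} $\mathcal S_r$ has bases $x_0,\ldots,x_r$, with $P_{x_0}=1$ and $P_{x_{i+1}}=x_i$.
Their values are $2,3,\ldots,r+2$.

\begin{definition}
Given a base system, the {\em predecessor} $M^-$ of a product $M$ is the polynomial defined as follows:
\begin{enumerate}
\item $1^-$ is the empty sum;
\item $z^-=P_z$ for a base $z$;
\item $(zN)^-=(|z|-1)\cdot N+N^-$ for a base $z$ and a non-empty product $N$.
\end{enumerate}
\end{definition}

Clearly $|M^-|=|M|-1$.
If $M=z_1\cdots z_d$ with $d\geq1$, then the summands of $M^-$ are the proper non-empty suffixes of $M$ and the summands of $P_{z_d}$.

\section{Base change}\label{secBC}

A base change is determined by a product $M$.
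It enlarges the first factor of $M$ and all factors above it, treating $M$ itself as one more base at the top.

\begin{definition}\label{defBC}
Let $\B$ be a base system and $M$ a non-empty chained product.
Let $y_0$ be the first factor of $M$, and let $y_0\prec\dots\prec y_t$ list the factors $y$ of $M$ with $y_0\preceq y$.
For each base $z\preceq y_t$, set
\[
z^*=\begin{cases}
z&\text{if $z\prec y_0$,}\\
y_i&\text{if $z=y_{i+1}$,}\\
\text{a new base}&\text{otherwise,}
\end{cases}
\]
where the new bases are pairwise distinct.
Extend $*$ to products and polynomials factor by factor.
The system $\B[M]$ consists of the bases of $\B$ and the new bases, with the following polynomials:
\begin{enumerate}
\item $P'_{y_i}=P_{y_i}+(P_{y_{i+1}})^*$ for $i<t$;
\item $P'_{y_t}=P_{y_t}+(M^-)^*$, where $M^-$ is computed in $\B$;
\item $P'_{z^*}=(P_z)^*$ if $z^*$ is new;
\item $P'_x=P_x$ for all other $x$.
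\end{enumerate}
\end{definition}

In other words, we glue a copy of the system below $y_t$ to the original, one position further down.
The next lemma says that neither part is distorted by the gluing.

\begin{lemma}\label{lemBC}
$\B[M]$ is a base system. If $\prec'$ denotes its order, then:
\begin{enumerate}
\item\label{itOld} $\prec'$ agrees with $\prec$ on $\B$, and every summand of $P_x$ is a summand of $P'_x$;
\item\label{itCopy} $*$ is injective, and for $z,w\preceq y_t$ we have $z\prec w$ if and only if $z^*\prec' w^*$;
\item\label{itSum} if $z\preceq y_t$ and $N$ is a summand of $P_z$, then $N^*$ is a summand of $P'_{z^*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Injectivity and the claims about summands are immediate.
Call $(u,v)$ an {\em old edge} if $u$ occurs in $P_v$.
The {\em copied edges} are the pairs $(u^*,v^*)$, where $(u,v)$ is an old edge with $v\preceq y_t$, and the pairs $(u^*,y_t)$, where $u$ occurs in $M^-$.
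Then $\prec'$ is the transitive closure of the set of all edges.
Let $F=\{z:z\prec y_0\}$ and $Y=\{y_0,\ldots,y_t\}$.
Every edge into $F$ is an old edge from $F$.
A base outside $F\cup Y$ meets only old edges if it belongs to $\B$, and only copied edges if it is new.

Set $p(z)=-3$ for $z\in F$, set $p(y_i)=2i+1$, and set $p(z)=2\cdot\#\{i:y_i\prec z\}$ for the other $z\in\B$.
For new bases put $p(z^*)=p(z)-2$; this equation also holds for $z=y_{i+1}$.
Along every edge, $p$ is non-decreasing.
It increases strictly if the edge meets $Y$ or leaves $F$.
A cycle would therefore lie inside $F$ or avoid $F\cup Y$, so it would be an old cycle or the copy of one.
Hence $\prec'$ is irreflexive.

Suppose that $a,b\in F\cup Y$ and $a\prec' b$.
If $b\in F$, then $a\prec b$.
If $b=y_i$, then $p(a)<p(b)$, so $a\in F\cup\{y_0,\ldots,y_{i-1}\}$ and again $a\prec b$.
A path between bases of $\B$ splits into old edges and subpaths with both endpoints in $F\cup Y$.
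This proves (\ref{itOld}).

A path from $z^*$ to $w^*$ avoids $y_t$, since $p(w^*)<p(y_t)$.
It splits into edges $(u^*,v^*)$ with $u\prec v$ and subpaths with both endpoints in $F\cup\{y_0,\ldots,y_{t-1}\}$.
The map $*$ is an order isomorphism from $F\cup\{y_1,\ldots,y_t\}$ onto this set, so $z\prec w$.
This proves (\ref{itCopy}).
By (\ref{itOld}) and (\ref{itCopy}), all summands in $\B[M]$ are chained.
\end{proof}

In view of the first item, we write $\prec$ for both orders from now on.

\section{Assigning ordinals to bases}\label{secOrd}

In this section and the next we work in $\ZFC$.

\begin{definition}
Let $n\geq1$.
An uncountable regular cardinal $\la$ is {\em $n$-subtle} if the following holds.
For every club $C\subseteq\la$ and every family of sets $A_s\subseteq\min s$ indexed by $s\in[\la]^n$, there is $H\in[C]^{n+1}$ such that $A_s=A_{s'}\cap\min s$ whenever $s,s'\in[H]^n$ and $\min s\leq\min s'$.
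\end{definition}

We use subtlety only through the following standard consequence.

\begin{lemma}\label{lemIndisc}
Let $\la$ be $n$-subtle and let $\mathfrak A$ be an expansion of $(\la,<)$ in a countable language.
There are $\ka_0<\dots<\ka_n<\la$ such that, for all $\be_0<\dots<\be_{t+1}$ among them, all formulas $\varphi$ and all parameters $\bar a<\be_0$,
\[\mathfrak A\models\varphi(\bar a,\be_0,\ldots,\be_t)\leftrightarrow\varphi(\bar a,\be_1,\ldots,\be_{t+1}).\]
\end{lemma}

\begin{proof}
Code the pairs $(\varphi,\bar a)$ by ordinals below $\la$, and let $C$ be the club of ordinals closed under the coding.
Let $A_s$ consist of the codes below $\min s$ of pairs with $\mathfrak A\models\varphi(\bar a,s)$.
Subtlety yields $H=\{\ka_0,\ldots,\ka_n\}$, any two $n$-element subsets of which have the same type over the set of ordinals below $\ka_0$.
Compare $H\setminus\{\ka_i\}$ with $H\setminus\{\ka_{i+1}\}$.
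We see that, in a tuple from $H$ which omits $\ka_i$, we may replace $\ka_{i+1}$ by $\ka_i$ without changing this type.
So all increasing tuples from $H$ of a given length have the same type over $\ka_0$.
In particular, the formula
\[\forall\bar a<b_0\ \big(\varphi(\bar a,b_0,\ldots,b_t)\leftrightarrow\varphi(\bar a,b_1,\ldots,b_{t+1})\big)\]
holds of $\ka_0,\ldots,\ka_{t+1}$, and therefore of $\be_0,\ldots,\be_{t+1}$.
\end{proof}

Fix a bound $d\geq1$ on degrees.
A {\em multiset} will mean a non-empty multiset of at most $d$ ordinals.
The relation $w\lhd\tau$ below expresses that the base changes determined by $w$ can be carried out on the ordinals below $\tau$.

\begin{definition}\label{defBound}
We define $w\lhd\tau$ by recursion on $\tau$.
If $w$ has size one, then $w\lhd\tau$ means that $w=\{\tau\}$.
Otherwise, it means that both of the following hold.
\begin{enumerate}[label=(\alph*)]
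\item\label{itSub} For every proper submultiset $v$ of $w$, there is $\tau'<\tau$ with $v\lhd\tau'$.
\item\label{itShift} Let $\be_0<\dots<\be_t$ be a final segment of the set of elements of $w$, and let $X\subseteq\tau$ be a finite set containing the elements of $w$.
Then there is a strictly increasing $f\colon X\to\be_t$ which fixes $X\cap\be_0$ pointwise, sends $\be_{i+1}$ to $\be_i$ for $i<t$, and satisfies $f(v)\lhd f(\tau')$ whenever $v\lhd\tau'$ and $v,\tau'$ are taken from $X$.
\end{enumerate}
\end{definition}

By \ref{itSub}, the elements of $w$ lie below $\tau$, so \ref{itShift} refers only to earlier stages of the recursion.

\begin{lemma}\label{lemStart}
If there is an $(r+d)$-subtle cardinal, then there are $\ka_0<\dots<\ka_r$ such that every multiset $w$ of these ordinals satisfies $w\lhd\tau$ for some $\tau$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemIndisc} to $(\la,<,\lhd)$, where $\lhd$ is regarded as $d$ relations, to obtain $\ka_0<\dots<\ka_{r+d}$.
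We show by induction on $e\geq2$ that $w\lhd\ka_{r+e}$ for every multiset $w$ of size $e$ from $\{\ka_0,\ldots,\ka_r\}$.
Condition \ref{itSub} follows from the induction hypothesis.

For \ref{itShift}, put $\be_{t+1}=\ka_{r+e}$ and let $\bar a$ list $X\cap\be_0$.
Take the conjunction of the atomic facts about the finite set $X\cup\{\be_{t+1}\}$ that do not involve $\be_{t+1}$, together with the inequalities $\xi<\be_{t+1}$ for $\xi\in X$.
Quantify existentially over all elements other than $\bar a,\be_1,\ldots,\be_{t+1}$.
The resulting formula holds of $\bar a,\be_1,\ldots,\be_{t+1}$, hence of $\bar a,\be_0,\ldots,\be_t$.
The new witnesses define $f$.
\end{proof}

\begin{definition}
Let $o$ map the bases of $\B$ to ordinals.
For a non-empty product $M=z_1\cdots z_e$, let $o(M)$ be the least $\tau$ with $\{o(z_1),\ldots,o(z_e)\}\lhd\tau$, if there is one.
We call $o$ an {\em assignment} for $\B$ if $o(N)$ is defined and $o(N)<o(x)$ whenever $N$ is a non-empty summand of $P_x$.
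\end{definition}

We have $o(z)\leq o(M)$ for each factor $z$ of $M$, so an assignment is strictly increasing with respect to $\prec$.

\begin{lemma}\label{lemAssign}
Let $o$ be an assignment for $\B$, and let $M$ be a non-empty chained product such that $o(M)$ is defined.
\begin{enumerate}
\item If $N$ is non-empty and is a proper divisor of $M$ or a summand of $M^-$, then $o(N)$ is defined and $o(N)<o(M)$.
\item The map $o$ extends to an assignment for $\B[M]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from Definition \ref{defBound}\ref{itSub} and the description of $M^-$ in Section \ref{secNot}.
For the second, we use the notation of Definition \ref{defBC}.
\begin{Cases}
\item ($M$ is a single base $z$).
The base change doubles $P_z$ and adds one base $z^*$, with polynomial $P_z$.
Put $o(z^*)=o(z)$.

\item ($M$ has degree at least two).
As $M$ is chained, the ordinals $\be_i=o(y_i)$ form a final segment of the ordinals of its factors.
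Let $X$ consist of $o(z)$ for $z\preceq y_t$, and of $o(N)$ for all non-empty summands $N$ of $M^-$ or of some $P_z$ with $z\preceq y_t$.
Then $X\subseteq o(M)$.
Take $f$ as in Definition \ref{defBound}\ref{itShift}, and put $o(z^*)=f(o(z))$ when $z^*$ is new.
By the choice of $f$, this equation holds for all $z\preceq y_t$.

For each summand $N$ as above, it follows that $o(N^*)$ is defined and $o(N^*)\leq f(o(N))$.
If $N$ is a summand of $P_z$, then $f(o(N))<f(o(z))=o(z^*)$.
If $N$ is a summand of $M^-$, then $f(o(N))<\be_t=o(y_t)$.
This accounts for all new summands.\qedhere
\end{Cases}
\end{proof}

\section{Subtle Goodstein walks}\label{secWalk}

\begin{definition}
Let $P$ be a polynomial in the bases of $\mathcal S_r$.
The {\em subtle Goodstein sequence starting on $P$} is the sequence of pairs $(\B_k,Q_k)$ given by $(\B_0,Q_0)=(\mathcal S_r,P)$ and the following recursion.
\begin{enumerate}
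\item If $Q_k$ is the empty sum, the sequence terminates.
\item Otherwise, write $Q_k=R+M$, where $M$ is the last summand.
Put $\B_{k+1}=\B_k[M]$, with the convention that $\B_k[1]=\B_k$.
Put $Q_{k+1}=R+M^-$, where $M^-$ is computed in $\B_{k+1}$.
\end{enumerate}
A {\em subtle Goodstein walk} is defined in the same way, except that $Q_k$ may be rewritten before each step.
One may replace each summand by any sum of its divisors with the same value, and arrange all summands in any order.
\end{definition}

Let $m_k$ be the value of $Q_k$ in $\B_k$.
Then $m_{k+1}$ is obtained by evaluating the expression for $m_k$ in the enlarged bases and subtracting one, and the process terminates exactly when $m_k=0$.

\begin{theorem}\label{theoWalk}
Let $P$ be a polynomial over $\mathcal S_r$ whose summands have degree at most $d$, where $d\geq1$.
If there is an $(r+d)$-subtle cardinal, then every subtle Goodstein walk starting on $P$ is finite.
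\end{theorem}

\begin{proof}
Take $\ka_0,\ldots,\ka_r$ from Lemma \ref{lemStart} and set $o(x_i)=\ka_i$.
This is an assignment for $\mathcal S_r$, and $o(M)$ is defined for all non-empty summands $M$ of $P$.
Give the empty product weight $1$ and a non-empty product $M$ weight $\om^{o(M)+1}$.
The weight of a polynomial is the natural sum of the weights of its summands.

By Lemma \ref{lemAssign}, we can extend $o$ at each step of the walk so that it remains an assignment and the weight of $Q_k$ remains defined.
Rewriting does not increase the weight, and base change leaves it as it was.
Subtracting one replaces a summand by finitely many summands whose weights are smaller powers of $\om$.
So the weights decrease strictly, and the walk is finite.
\end{proof}

\section{A shift-invariant truth predicate}\label{secTheory}

The rest of the paper shows that the large cardinals are needed.
We argue in ${\sf ACA}_0$, which is conservative over $\PA$ and proves the completeness theorem for countable theories \cite{Simpson}.

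The {\em objects} over a base system $\B$ are built from natural numbers and bases of $\B$ by forming formal ordered pairs.
Bases are here treated as symbols, and their values play no role.
The objects form a structure $\Obj(\B)$ for the language $\Lang$ with the following symbols:
\begin{enumerate}
\item equality and the pairing function $\langle\cdot,\cdot\rangle$;
\item a predicate for $\N$ and the operations $0,1,+,\times$, where the last two return $0$ unless both arguments are numbers;
\item a relation $a\sqsubset b$, meaning that $b$ is a base and that $z\prec b$ for every base $z$ occurring in $a$.
\end{enumerate}
An injection between sets of bases that preserves and reflects $\prec$ extends to an $\Lang$-embedding on the objects built from those bases.

Let $\Lang_\ka$ extend $\Lang$ by constants $\ka_0,\ka_1,\ldots$\,.
An {\em admissible interpretation} of finitely many of these constants is an interpretation in some $\Obj(\B)$ by bases with $\ka_i\prec\ka_j$ whenever $i<j$.
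For a quantifier-free $\Lang$-formula $\theta(x,u,v_1,\ldots,v_n)$, let $\ulcorner\theta\urcorner$ be a numeral coding $\theta$ together with its list of variables, and define the term
\[[\theta](b,v_1,\ldots,v_n)=\langle\cdots\langle\langle\ulcorner\theta\urcorner,b\rangle,v_1\rangle,\ldots,v_n\rangle.\]
In $\Obj(\B)$, the value of this term determines $\theta$, $b$ and $\bar v$.

\begin{definition}
The theory $\K$ has the language $\Lang_\ka$ with a further unary predicate $T$.
Its axioms are the following.
\begin{enumerate}[label=(K\arabic*)]
\item\label{axOne} All universal $\Lang_\ka$-sentences that are true under every admissible interpretation.
\item\label{axTwo} For each $i$ and each $\theta$ as above,
\[\forall\bar v\ \Big(T[\theta](\ka_i,\bar v)\leftrightarrow\neg\exists x,u\sqsubset\ka_i\ \big(\theta(x,u,\bar v)\wedge Tx\big)\Big).\]
\item\label{axThree} For each $\Lang$-term $t$ and all $s\leq l$,
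\[\forall\bar v\sqsubset\ka_s\ \big(T\,t(\bar v,\ka_{s+1},\ldots,\ka_{l+1})\to T\,t(\bar v,\ka_s,\ldots,\ka_l)\big).\]
\end{enumerate}
We write $\K_r$ for the part of $\K$ in which all indices of constants are less than $r$.
\end{definition}

For the rest of this section, fix a countable model of $\K$ with its satisfaction relation.
Let $D_i=\{a:a\sqsubset\ka_i\}$.
The following facts are consequences of \ref{axOne}.
\begin{quote}
$(\dagger)$\ Pairing is injective.
Each $D_i$ contains the numbers, and is closed under the functions of $\Lang$ and under taking components of pairs.
Moreover $D_i\cup\{\ka_i\}\subseteq D_{i+1}$, and $a\sqsubset b\in D_i$ implies $a\in D_i$.
\end{quote}
We regard the $D_i$ and $D=\bigcup_iD_i$ as structures for $\Lang\cup\{T\}$.
Call a formula $\varphi(\bar v,b_0,\ldots,b_l)$ of this language {\em bounded} if each of its quantifiers is restricted to $u\sqsubset b_i$ for some $i$.

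\begin{lemma}\label{lemTrans}
For each bounded $\varphi(\bar v,b_0,\ldots,b_l)$ there are $e\geq l$ and an $\Lang$-term $t_\varphi(\bar v,b_0,\ldots,b_e)$ such that, for all $s$ and all $\bar a\in D_{s+l}$,
\[\varphi(\bar a,\ka_s,\ldots,\ka_{s+l})\leftrightarrow T\,t_\varphi(\bar a,\ka_s,\ldots,\ka_{s+e}).\]
\end{lemma}

\begin{proof}
We use induction on $\varphi$.
If $\varphi$ is $Tt$, take $t_\varphi=t$.
In all other cases we take $t_\varphi=[\theta](b_{e+1},\bar v,b_0,\ldots,b_e)$, where $e\geq l$ is large enough for the terms already constructed and $\theta$ is given by the following table.
\[
\begin{array}{l|l}
\varphi&\theta\\\hline
\top&0\neq0\\
\text{an atomic $\Lang$-formula $\alpha$}&\neg\alpha\wedge x=t_\top\\
\neg(\psi\vee\chi)&x=t_\psi\vee x=t_\chi\\
\neg\exists u\sqsubset b_i\ \psi&u\sqsubset b_i\wedge x=t_\psi
\end{array}
\]
By $(\dagger)$, the relevant values of the terms in the right column lie in $D_{s+e+1}$.
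So the equivalence follows from \ref{axTwo} and the induction hypothesis.
Every bounded formula is equivalent to one built in this way.
\end{proof}

Define a membership relation on $D$ by
\[x\mem y\ \Longleftrightarrow\ \exists b,c\ \big(y=\langle b,c\rangle\wedge x\sqsubset b\wedge T\langle c,x\rangle\big).\]
By $(\dagger)$, each $D_i$ is $E$-transitive.
{\em Definable} will mean definable in $D$ with parameters.
A definable class is {\em small} if it is contained in some $D_i$.

\begin{lemma}\label{lemD}
\
\begin{enumerate}
\item\label{itElem} Each $D_s$ is an elementary substructure of $D$.
\item\label{itInd} For every formula $\psi$, all $s\leq l$ and all $\bar a\in D_s$,
\[D\models\psi(\bar a,\ka_s,\ldots,\ka_l)\leftrightarrow\psi(\bar a,\ka_{s+1},\ldots,\ka_{l+1}).\]
\item\label{itComp} The small classes are exactly the classes $\{x:x\mem y\}$ with $y\in D$.
\end{enumerate}
\end{lemma}

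\begin{proof}
For bounded $\psi$, item (\ref{itInd}) follows by applying Lemma \ref{lemTrans} and \ref{axThree} to both $\psi$ and $\neg\psi$.
Relativizing all quantifiers of a formula to $b_0$, we conclude that $D_s$ is elementary in $D_{s+1}$.
This gives (\ref{itElem}), and also provides $D$ with a satisfaction relation.
The general case of (\ref{itInd}) reduces to the bounded one, by relativizing the two sides to $D_{l+1}$ and $D_{l+2}$.

For (\ref{itComp}), each class $\{x:x\mem y\}$ is small by transitivity.
Conversely, let $\psi(\bar a,w)$ define a small class, and choose $s$ so that $D_s$ contains this class and $\bar a$.
Let $t(\bar v,w,b_0,\ldots,b_e)$ be given by Lemma \ref{lemTrans} for the relativization of $\neg\psi$ to $b_0$.
Let $\theta(x,u,\bar v,\bar b,w)$ be the formula $x=t$.
For $w\in D_s$, item (\ref{itElem}) and \ref{axTwo} yield
\[\psi(\bar a,w)\leftrightarrow T[\theta](\ka_{s+e+1},\bar a,\ka_s,\ldots,\ka_{s+e},w).\]
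The right side has the form $T\langle c,w\rangle$, where $c$ does not depend on $w$.
Take $y=\langle\ka_s,c\rangle$.
\end{proof}

In particular, we can quantify over small classes within $D$.
The relation $E$ need not be extensional or well-founded.
We remedy this in the usual way, by taking its well-founded part modulo bisimulation (cf.~\cite{FriedmanExt}).

Let $W$ be the class of those $y$ which belong to no small class $X$ such that every element of $X$ has an $E$-element in $X$.
Then $y\in W$ if and only if all $E$-elements of $y$ are in $W$.
Every non-empty definable subclass of $W$ has an $E$-minimal element, as one sees by intersecting it with a large enough $D_i$.

A relation $B$ is a {\em bisimulation} if, whenever $x\mathrel By$, each $E$-element of $x$ is $B$-related to an $E$-element of $y$, and conversely.
Write $x\sim y$ if $\langle x,y\rangle$ belongs to some small bisimulation.
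The restriction of a definable bisimulation to $D_i$ is a small bisimulation, so $\sim$ is the largest definable bisimulation.
Hence $\sim$ is an equivalence relation, and $x\sim y$ holds exactly when $x$ and $y$ have the same $E$-elements up to $\sim$.

Let $V=W/{\sim}$, with $[x]\in[y]$ if $x\sim x'\mem y$ for some $x'$.
Let $U_i$ consist of the elements of $V$ that have a representative in $D_i$.
By ${\sf ZF}^-$ we mean $\sf ZF$ without the power set axiom, formulated with collection.

\begin{lemma}\label{lemV}
Each $U_i$ is a transitive elementary substructure of $V$, and every definable subclass of $U_i$ is a set of $V$.
Moreover, $V\models{\sf ZF}^-$.
\end{lemma}

\begin{proof}
Transitivity is inherited from $D_i$.
Elementarity follows from Lemma \ref{lemD}(\ref{itElem}), since $V$ is interpreted in $D$ without parameters.
Given a definable $X\subseteq U_i$, take $y$ whose $E$-elements are the $x\in W\cap D_i$ with $[x]\in X$.
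Then $y\in W$, and the members of $[y]$ are the elements of $X$.

Extensionality and foundation hold by construction.
Separation, pairing and union hold because the required set is always a definable subclass of some $U_i$.
By elementarity, $U_i$ witnesses every instance of collection with parameters in $U_i$.
For the same reason $U_0$ is an inductive set.
\end{proof}

The constructible universe $L$ of $V$ is therefore a model of ${\sf ZF}^-$ with a definable well-order $<_L$.
The next argument follows the familiar treatment of Silver indiscernibles \cite{Kanamori}.

\begin{lemma}\label{lemL}
$L\models\SUB$.
\end{lemma}

\begin{proof}
Let $\la_i$ be the set of ordinals in $U_i$.
By Lemma \ref{lemV}, it is a limit ordinal of $V$ above $\om$, and $L_{\la_i}\subseteq U_i$.
It is defined from $\ka_i$ by a formula that does not depend on $i$, so $\la_i<\la_{i+1}$.
Every element of $L$ lies in some $L_{\la_i}$.

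We claim that increasing tuples of equal length from $\{\la_i:i\geq s\}$ satisfy the same formulas in $L$, with parameters from $L_{\la_s}$.
Indeed, suppose that such a tuple omits $\la_j$, where $j\geq s$.
By Lemma \ref{lemD}(\ref{itInd}) we may lower all its indices above $j$ by one, treating the earlier entries as parameters.
Repeating this turns the tuple into an initial segment of $\la_s,\la_{s+1},\ldots$\,.
We use the claim freely below.
\medskip

\noindent{\em Power set.}
Let $y\in L_{\la_s}$, and suppose that some subset of $y$ in $L$ lies outside $L_{\la_s}$.
Then, for each $i\geq s$, there is a $<_L$-least subset $z_i$ of $y$ outside $L_{\la_i}$.
For $x\in y$ we have $x\in z_i$ if and only if $x\in z_s$.
So $z_s$ lies in no $L_{\la_i}$, which is impossible.
Thus $L\models\ZFC$, and we now argue in $L$.
\medskip

\noindent{\em Regularity.}
Suppose that $\la_0$ is singular, so that $\la_1$ is too.
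For $i\leq1$, let $f_i$ be the $<_L$-least cofinal map from a smaller ordinal into $\la_i$.
The domain and the values of $f_0$ belong to $L_{\la_0}$, so $f_1$ has the same domain and the same values.
This is absurd.
Hence all $\la_i$ are regular.
\medskip

\noindent{\em Subtlety.}
Suppose that $\la_{n+1}$ is not $n$-subtle.
Then no $\la_i$ is; let $(C^i,A^i)$ be the $<_L$-least counterexample for $\la_i$.
If $i\leq n$ and $\alpha<\la_i$, then $\min(C^i\setminus\alpha)$ lies below $\la_i$, so it equals $\min(C^{n+1}\setminus\alpha)$.
As $C^{n+1}$ is closed, it contains $H=\{\la_0,\ldots,\la_n\}$.
Let $s,s'\in[H]^n$ with $\min s\leq\min s'$.
The tuples $(s,\la_{n+1})$ and $(s',\la_{n+1})$ satisfy the same formulas with parameters below $\min s$, so $A^{n+1}_s=A^{n+1}_{s'}\cap\min s$.
This contradicts the choice of $(C^{n+1},A^{n+1})$.
\end{proof}

\begin{proposition}\label{propK}
If $\K$ is consistent, then $\SUB$ is $1$-consistent.
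\end{proposition}

\begin{proof}
By the formalized Matiyasevich theorem \cite{HP}, it suffices to consider a polynomial equation $p=q$ with natural coefficients and no solution in $\N$, and to show that it has no solution in the $\om$ of $L$.

Induction along this $\om$ holds for all properties definable in $D$, by Lemma \ref{lemV}.
Quantifying over small classes that code partial solutions, we can therefore define a map $h$ from it into the numbers of $D$ with $h(0)=0$ and $h(n+1)=h(n)+1$.
The recursion equations for $+$ and $\times$ are among the axioms \ref{axOne}, so induction shows that $h$ preserves both operations.
But \ref{axOne} also says that $p=q$ has no solution in the numbers of $D$.
\end{proof}

\section{Independence}\label{secInd}

It remains to derive the consistency of $\K$ from termination.
We first put a hypothetical inconsistency into a form that can be executed.

\begin{definition}
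A {\em condition} is a finite set $\Gamma$ of quantifier-free $\Lang_\ka$-formulas and formulas $Tt$, where $t$ is an $\Lang_\ka$-term.
An {\em $r$-refutation} of a condition is a finite tree of conditions with that condition at the root, in which all indices of constants are less than $r$ and each node $\Gamma$ is of one of the following kinds.
\begin{description}
\item[Absurdity.] $\Gamma$ is a leaf, and its $\Lang_\ka$-formulas are not jointly satisfiable under any admissible interpretation.
\item[Cut.] The children of $\Gamma$ are $\Gamma\cup\{\alpha\}$ and $\Gamma\cup\{\neg\alpha\}$, where $\alpha$ is a quantifier-free $\Lang_\ka$-formula whose variables occur in $\Gamma$.
\item[Equality.] $\Gamma$ contains $Tt$ and $t=t'$, and its child is $\Gamma\cup\{Tt'\}$.
\item[Shift.] $\Gamma$ contains $T\,t(\bar p,\ka_{s+1},\ldots,\ka_{l+1})$ and the formulas $\bar p\sqsubset\ka_s$, where $t$ is an $\Lang$-term.
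Its child is $\Gamma\cup\{T\,t(\bar p,\ka_s,\ldots,\ka_l)\}$.
\item[Split.] There is a {\em principal term} $[\theta](\ka_i,\bar t)$, whose variables occur in $\Gamma$.
The left child is $\Gamma\cup\{T[\theta](\ka_i,\bar t)\}$.
The right child is
\[\Gamma\cup\{x\sqsubset\ka_i,\ u\sqsubset\ka_i,\ \theta(x,u,\bar t),\ Tx\},\]
where $x,u$ are new variables.
\item[Clash.] $\Gamma$ is a leaf that contains $T[\theta](\ka_i,\bar t)$, $p\sqsubset\ka_i$, $q\sqsubset\ka_i$, $\theta(p,q,\bar t)$ and $Tp$, for some terms $p,q,\bar t$.
\end{description}
\end{definition}

\begin{lemma}\label{lemRef}
If the empty condition has no $r$-refutation, then $\K_r$ is consistent.
\end{lemma}

\begin{proof}
When Cut, Equality, Shift or Split is applied to a condition with no $r$-refutation, some child has none.
So there is an increasing sequence of such conditions in which every applicable instance of these rules is eventually applied.
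Let $\Gamma_\infty$ be its union.

Take the terms in the variables of $\Gamma_\infty$, and identify $t$ with $t'$ when $t=t'$ belongs to $\Gamma_\infty$.
By Cut and Absurdity, we obtain a structure that satisfies exactly the quantifier-free $\Lang_\ka$-formulas in $\Gamma_\infty$, and in which \ref{axOne} holds.
Let $T$ hold of $t$ when $Tt\in\Gamma_\infty$; this is well defined by Equality.
Split and Clash give \ref{axTwo}, and Shift gives \ref{axThree}.
The axioms are equivalent to $\forall\exists$ sentences, so consistency follows by Herbrand's theorem.
\end{proof}

Next we describe what a terminating sequence must do.
Fix $r\geq1$.
A {\em frame} is a chain of bases $\bar b=(b_0\prec\dots\prec b_r)$, and $\bar b^{\,n}$ denotes the product $(b_0b_1\cdots b_r)^n$, written out as a word.
A product is {\em stored below} a base $b$ if it is a summand of $P_z$ for some $z\preceq b$.
By Lemma \ref{lemBC}(\ref{itOld}), it then remains stored below $b$ after any base change.

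\begin{lemma}\label{lemRun}
Suppose that the subtle Goodstein sequence $(\B_k,Q_k)$ starting on a power of $x_0\cdots x_r$ terminates.
Let $\bar b$ be a frame and $n\geq1$.
\begin{enumerate}
\item\label{itRound} Let $\bar b^{\,n+1}$ be a summand of $Q_k$, and let $s\leq r$.
Then, at some step $l\geq k$, a base change is made whose chain $y_0,\ldots,y_t$ is $b_s,\ldots,b_r$.
After it, $\bar b^{\,n}$ is a summand of $Q_{l+1}$, and $(\bar b^{\,n})^*$ is stored below $b_r$.
\item\label{itReach} If $\bar b^{\,n}$ is a summand of $Q_k$ and $N$ is stored below $b_r$ in $\B_k$, then $N$ is a summand of $Q_l$ for some $l>k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the sequence terminates, each summand $M$ of $Q_k$ is eventually the last one.
At that step the base change given by $M$ is made, and $M$ is replaced by $M^-$.

For (\ref{itRound}), the product $M=b_s\cdots b_r\bar b^{\,n}$ is a suffix of $\bar b^{\,n+1}$.
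So it is the last summand at some step $l\geq k$.
Its chain is $b_s,\ldots,b_r$, and $\bar b^{\,n}$ is a summand of $M^-$.

For (\ref{itReach}), note that the last factor of every non-empty product in this sequence is its $\prec$-greatest factor.
This holds initially, and is preserved by taking suffixes and by $*$.
We prove the claim for any summand of any $Q_{k'}$, $k'\geq k$, whose last factor $b$ has $N$ stored below it in $\B_k$, by induction on $b$ along the order of $\B_k$.
All summands of $P_b$ appear at a later step.
Either $N$ is one of them, or $N$ is stored below the last factor of one of them.
\end{proof}

We come to the central argument.
At a Split we follow the left child, asserting $T[\theta](\ka_i,\bar t)$, and store a copy of our state as a promise to follow the right child if a counterexample turns up.
A Clash supplies such a counterexample.
Before resuming the stored state, we copy the counterexample's own promise to a place where that state can reach it.

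\begin{proposition}\label{propRun}
Let $r\geq1$.
If the subtle Goodstein sequence starting on $(x_0\cdots x_r)^n$ terminates for every $n$, then $\K_r$ is consistent.
\end{proposition}

\begin{proof}
By Lemma \ref{lemRef}, it suffices to derive a contradiction from an $r$-refutation of the empty condition.
For each node $\nu$, let $\Gamma_\nu$ be its condition, and let $n(\nu)$ be $r+1$ plus the height of the subtree at $\nu$.
Let $(\B_k,Q_k)$ be the sequence starting on $(x_0\cdots x_r)^{n(\nu_0)}$, where $\nu_0$ is the root.

We define {\em states} and {\em promises} over a base system $\B$ by simultaneous induction.
A state is a tuple $(\nu,\bar b,\sigma,c)$ such that:
\begin{enumerate}
\item $\nu$ is a node and $\bar b$ is a frame;
\item $\sigma$ assigns objects $a\sqsubset b_r$ to the variables of $\Gamma_\nu$, and the $\Lang_\ka$-formulas of $\Gamma_\nu$ are true under $\sigma$ when each $\ka_i$ is interpreted as $b_i$;
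\item $c$ assigns to each formula $Tt$ in $\Gamma_\nu$ a promise for the value of $t$ that lies below $b_r$.
\end{enumerate}
A {\em promise for $a$} is a state $(\mu,\bar b',\sigma',c')$ such that $\mu$ is a Split whose principal term has value $a$ under $\bar b'$ and $\sigma'$.
It {\em lies below} a base $b$ if $(\bar b')^n$ is stored below $b$ for some $n\geq n(\mu)-1$.

Every base occurring in a state, including those in its nested promises, is $\preceq$ the top base of its frame.
Lemma \ref{lemBC} therefore has two consequences.
First, states and promises keep all these properties after a base change.
Second, suppose that the chain of the base change ends with $y_t$, and that $\rho$ is a state whose top base is $\preceq y_t$.
Applying $*$ to all bases in $\rho$ yields a state $\rho^*$ over the new system.
If $\rho$ is a promise for $a$, then $\rho^*$ is a promise for $a^*$; and if $\rho$ lies below $b\preceq y_t$, then $\rho^*$ lies below $b^*$.

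Say that a state $(\nu,\bar b,\sigma,c)$ over $\B_k$ is {\em active at time $k$} if $\bar b^{\,n}$ is a summand of $Q_k$ for some $n\geq n(\nu)$.
The state $(\nu_0,(x_0,\ldots,x_r),\varnothing,\varnothing)$ is active at time $0$.
As the sequence terminates, there is a last time $k$ at which some state is active.
Among the states active at time $k$, choose $\rho=(\nu,\bar b,\sigma,c)$ with $n(\nu)$ least.
We obtain a contradiction according to the kind of $\nu$.

\begin{Cases}
\item (Absurdity).
This is excluded by the definition of a state.

\item (Cut or Equality).
At a Cut, pass to the child whose new formula is true under $\sigma$.
At an Equality, pass to the child and use the promise for $Tt$ also for $Tt'$.
The new state is active at time $k$, contrary to the minimality of $n(\nu)$.

\item (Shift).
Let $\bar a$ be the values of $\bar p$, so that $\bar a\sqsubset b_s$.
The state $\rho$ holds a promise $\pi$ for $t(\bar a,b_{s+1},\ldots,b_{l+1})$ that lies below $b_r$.
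Apply Lemma \ref{lemRun}(\ref{itRound}) with this $s$, noting that $s<r$.
The resulting map $*$ fixes $\bar a$ and sends $b_{i+1}$ to $b_i$ for $s\leq i<r$.
Hence $\pi^*$ is a promise for $t(\bar a,b_s,\ldots,b_l)$ that lies below $b_{r-1}$, and so below $b_r$.
Adding it to $c$ gives a state at the child of $\nu$ which is active after time $k$.

\item (Split).
Let $a$ be the value of the principal term.
All indices of constants are less than $r$, so $a\sqsubset b_r$.
Apply Lemma \ref{lemRun}(\ref{itRound}) with $s=r$.
The resulting map $*$ fixes $a$, so $\rho^*$ is a promise for $a$.
It lies below $b_r$, because $(\bar b^{\,n})^*$ is now stored below $b_r$ for some $n\geq n(\nu)-1$.
Adding $\rho^*$ to $c$ gives a state at the left child of $\nu$ which is active after time $k$.

\item (Clash).
Let $\bar a,g,h$ be the values of $\bar t,p,q$.
Then $g,h\sqsubset b_i$, and $\theta(g,h,\bar a)$ holds.
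The state $\rho$ holds a promise $\pi$ for $g$ and a promise $\rho'=(\mu,\bar b',\sigma',c')$ for $[\theta](b_i,\bar a)$, both lying below $b_r$.

Apply Lemma \ref{lemRun}(\ref{itRound}) with $s=i$, and do so $r-i$ times in succession.
This is possible since $n(\nu)\geq r+1$, and it leaves a positive power of $b_0\cdots b_r$ as a summand.
Each of the resulting maps fixes $g$, and takes a promise lying below $b_{j+1}$ to one lying below $b_j$, for $i\leq j<r$.
Applying them in turn to $\pi$, we obtain a promise $\pi'$ for $g$ that lies below $b_i$.

The principal term of $\mu$ has value $[\theta](b_i,\bar a)$ in $\rho'$.
It is therefore of the form $[\theta](\ka_{i'},\bar t')$, where $b'_{i'}=b_i$ and the terms $\bar t'$ have values $\bar a$.
Extend $\sigma'$ by sending the new variables $x,u$ of the right child of $\mu$ to $g,h$, and extend $c'$ by sending $Tx$ to $\pi'$.
Since $b_i=b'_{i'}\prec b'_r$, this gives a state at that child, with frame $\bar b'$.
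Finally, $(\bar b')^n$ is still stored below $b_r$ for some $n\geq n(\mu)-1$.
By Lemma \ref{lemRun}(\ref{itReach}), the new state is active at some time after $k$.\qedhere
\end{Cases}
\end{proof}

We can now put the two halves together.

\begin{theorem}\label{theoMain}
The following are equivalent, provably in $\PA$.
\begin{enumerate}
\item\label{mainOne} For all $r$ and $n$, the subtle Goodstein sequence starting on $(x_0\cdots x_r)^n$ terminates.
\item\label{mainTwo} For every $r$ and every polynomial $P$ over $\mathcal S_r$, there is a finite bound on the lengths of the subtle Goodstein walks starting on $P$.
\item\label{mainThree} $\SUB$ is $1$-consistent.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (\ref{mainOne}).
By Proposition \ref{propRun}, every $\K_r$ is consistent, and hence so is $\K$.
Proposition \ref{propK} yields (\ref{mainThree}).

Assume (\ref{mainThree}) and fix $P$.
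Up to the names of new bases, the walks starting on $P$ form a computable tree with computably bounded branching.
By Theorem \ref{theoWalk} and K\"onig's lemma, $\SUB$ proves the $\Sigma^0_1$ sentence that this tree is finite.
The proof is obtained from that of the theorem by substituting numerals, so its existence is verifiable in $\PA$.
This gives (\ref{mainTwo}), which trivially implies (\ref{mainOne}).
\end{proof}

\begin{corollary}
If $\ZFC$ is consistent, then it does not prove that all subtle Goodstein sequences terminate.
The same holds with $\SUB$ in place of $\ZFC$.
\end{corollary}

\begin{proof}
Termination implies the consistency of both theories, so G\"odel's second incompleteness theorem applies.
\end{proof}

For $\ZFC$, a fixed number of initial bases is enough.

\begin{corollary}\label{corFixed}
There is an $r$ such that $\ZFC$, if consistent, does not prove that the subtle Goodstein sequence starting on $(x_0\cdots x_r)^n$ terminates for all $n$.
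\end{corollary}

\begin{proof}
Let $\chi$ be the conjunction of Robinson arithmetic and ${\rm Con}(\ZFC)$.
As $\SUB$ proves that there is an inaccessible cardinal, $\chi$ holds in the $\om$ of $L$.
By Lemma \ref{lemD}(\ref{itElem}), the same definitions interpret $\chi$ in $D_0$.
This is expressed by a single sentence, and our proof of it used only $(\dagger)$, \ref{axTwo} and \ref{axThree}.
By compactness it follows from finitely many of these axioms, and $\PA$ verifies that they belong to some $\K_r$.
If $\ZFC$ is inconsistent, then so is $\chi$.
Thus $\PA$ proves that the consistency of $\K_r$ implies that of $\ZFC$.
Now apply Proposition \ref{propRun}.
\end{proof}

\begin{corollary}
Suppose that $\SUB$ is $1$-consistent, and let $G(r,n)$ be the length of the subtle Goodstein sequence starting on $(x_0\cdots x_r)^n$.
Then $G$ is a total computable function that is not bounded by any provably total computable function of $\SUB$.
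\end{corollary}

\begin{proof}
Suppose that $f$ were such a bound.
Let $\pi$ be the true $\Pi^0_1$ sentence saying that, whenever $f(r,n)$ converges, the corresponding sequence has length at most $f(r,n)$.
By Theorem \ref{theoMain}, $\SUB+\pi$ proves that $\SUB$ is $1$-consistent, and so it proves its own consistency.
Hence $\SUB$ refutes $\pi$, contrary to $1$-consistency.
\end{proof}

\section{Concluding remarks}\label{secConc}

We have seen that a Goodstein principle can require large cardinals even when its notation uses nothing beyond polynomials.
The strength comes from the base change, which preserves old expressions inside the bases and shifts several bases at once.

Corollary \ref{corFixed} gives no useful value of $r$.
Lemma \ref{lemTrans} spends a new constant on each level of nesting in a formula, which is surely wasteful.
It would be interesting to find the least $r$ for which termination is unprovable in $\ZFC$, and to determine the strength of the process for smaller $r$.

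Our walks allow less freedom than those of \cite{FWWalk,FWFast}, where any term with the right value may be chosen.
The ordinal assignment respects $\prec$, but we have not shown that it can be made to respect the numerical order of the bases.
We do not know whether there is a natural variant of the process, of the same strength, in which each number has a normal form determined by its value and the current bases.

Finally, the only property of the ordinals used for termination is that finite configurations can be shifted along a chain.
One may ask which base changes on polynomials correspond to other regions of the large cardinal hierarchy, such as measurable or Woodin cardinals.

\begin{thebibliography}{99}

\bibitem{AFWW} T.~Arai, D.~Fern\'andez-Duque, S.~Wainer and A.~Weiermann.
Predicatively unprovable termination of the Ackermannian Goodstein process.
{\em Proc. Amer. Math. Soc.} 148 (2020), 3567--3582.

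\bibitem{Baumgartner} J.~E. Baumgartner.
Ineffability properties of cardinals I.
In {\em Infinite and Finite Sets}, North-Holland, 1975, 109--130.

\bibitem{Buchholz} W.~Buchholz.
An independence result for $(\Pi^1_1\text{-CA})+\text{BI}$.
{\em Ann. Pure Appl. Logic} 33 (1987), 131--155.

\bibitem{Carlson} T.~J. Carlson.
Elementary patterns of resemblance.
{\em Ann. Pure Appl. Logic} 108 (2001), 19--77.

\bibitem{Coquand} T.~Coquand.
A semantics of evidence for classical arithmetic.
{\em J. Symbolic Logic} 60 (1995), 325--337.

\bibitem{Dougherty} R.~Dougherty.
Critical points in an algebra of elementary embeddings.
{\em Ann. Pure Appl. Logic} 65 (1993), 211--241.

\bibitem{FMW} D.~Fern\'andez-Duque, M.~Morreel and A.~Weiermann.
The Ouroboros Goodstein principle.
arXiv:2603.19981, 2026.

\bibitem{FWWalk} D.~Fern\'andez-Duque and A.~Weiermann.
A walk with Goodstein.
arXiv:2004.09110, 2020.

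\bibitem{FWFast} D.~Fern\'andez-Duque and A.~Weiermann.
Fast Goodstein walks.
arXiv:2111.15328, 2021.

\bibitem{FWFractal} D.~Fern\'andez-Duque and A.~Weiermann.
The fractal Goodstein principle.
Preprint, 2025.

\bibitem{FriedmanExt} H.~Friedman.
The consistency of classical set theory relative to a set theory with intuitionistic logic.
{\em J. Symbolic Logic} 38 (1973), 315--319.

\bibitem{FriedmanFinite} H.~Friedman.
Finite functions and the necessary use of large cardinals.
{\em Ann. of Math.} 148 (1998), 803--893.

\bibitem{FriedmanSubtle} H.~Friedman.
Subtle cardinals and linear orderings.
{\em Ann. Pure Appl. Logic} 107 (2001), 1--34.

\bibitem{FriedmanKernel} H.~Friedman.
The upper shift kernel theorems.
Manuscript, 2010.

\bibitem{GW} O.~Gjetaj and A.~Weiermann.
Goodstein at the second threshold: an independence result for $ID_2$.
arXiv:2604.00771, 2026.

\bibitem{Goodstein} R.~L. Goodstein.
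On the restricted ordinal theorem.
{\em J. Symbolic Logic} 9 (1944), 33--41.

\bibitem{HP} P.~H\'ajek and P.~Pudl\'ak.
{\em Metamathematics of First-Order Arithmetic.}
Springer, 1993.

\bibitem{Kanamori} A.~Kanamori.
{\em The Higher Infinite.}
Second edition, Springer, 2003.

\bibitem{KP} L.~Kirby and J.~Paris.
Accessible independence results for Peano arithmetic.
{\em Bull. London Math. Soc.} 14 (1982), 285--293.

\bibitem{Qi} R.~Qi.
Notes on Laver tables.
arXiv:2501.06733, version of July 2026.

\bibitem{Simpson} S.~G. Simpson.
{\em Subsystems of Second Order Arithmetic.}
Second edition, Cambridge University Press, 2009.

\end{thebibliography}

\end{document}
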